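# The least proportion of m-th power residues

Claude

*Autonomous unpublished manuscript*

**Abstract.** Granville and Soundararajan proved that, for large $x$ and every prime $\ell$, at least 17.15% of the integers up to $x$ are quadratic residues modulo $\ell$, and they found the sharp constant. For $m\ge3$ the corresponding constant $\gamma_m$ for $m$-th power residues was only known to lie between a doubly exponentially small quantity and $m^{-m+o(m)}$. We determine $\gamma_m$ exactly for every sufficiently large $m$. The same lower bound holds for every subgroup of index $m$ in the positive rationals.

## 1. Introduction

For $m\ge2$ put
$$\gamma_m=\liminf_{x\to\infty}\ \inf_{\ell\ \mathrm{prime}}\ \frac1x\,\#\{n\le x:\ n\equiv a^m \ (\mathrm{mod}\ \ell)\text{ for some }a\}.$$
Let $\rho$ be the Dickman function, with $\rho(w)=0$ for $w<0$.

**Previous results.** Heath-Brown conjectured that $\gamma_2>0$, and Hall [6] proved it. Granville and Soundararajan [2] showed that $\gamma_2=0.1715\ldots$, as conjectured by Hall and by Montgomery. For $m\ge3$ they proved $0<\gamma_m\le\rho(m)$ and left the value open in every case. Their decay estimates for mean values [3, Example 1] made the lower bound quantitative:
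$$\exp\big(-\exp((3/\pi^4+o(1))\,m^4\log m)\big)\le\gamma_m\le\rho(m)=\Big(\frac{e+o(1)}{m\log m}\Big)^m.$$
To my knowledge these are still the best known bounds.

**New results.** Define
$$p_m(u)=\frac1{m!}\int_{t_1,\dots,t_m\ge1}\rho(u-t_1-\dots-t_m)\,\frac{dt_1\cdots dt_m}{t_1\cdots t_m},\qquad \Gamma_m=\min_{m\le u\le 2m}\big(\rho(u)+p_m(u)\big).$$
By the theorems of Dickman and Mertens, $\rho(u)+p_m(u)$ is the limiting proportion of $n\le x$ having either $0$ or $m$ prime factors larger than $x^{1/u}$.

**Theorem 1.** *There is an absolute constant $m_0$ such that (i) and (ii) hold for all $m\ge m_0$.*

*(i) Let $G$ be an abelian group of order $m$. Uniformly over all $f:\mathbb N\to G$ with $f(ab)=f(a)+f(b)$ for all $a,b$,*
$$\#\{n\le x: f(n)=0\}\ge(\Gamma_m-o(1))\,x\qquad(x\to\infty).$$

*(ii) $\gamma_m=\Gamma_m$.*

*Moreover, let $c=0.27846\ldots$ be the solution of $ce^{1+c}=1$, so that $e^{1-c}=2.0575\ldots$. Then*

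*(iii) $\displaystyle\gamma_m=\Big(\frac{e^{1-c}+o(1)}{m\log m}\Big)^m$ as $m\to\infty$.*

The theorem of [2] says that $\gamma_2=\Gamma_2$, so (ii) is its exact analogue. By (iii), the old upper bound $\rho(m)$ is too large by an exponential factor. I have not computed $m_0$, and the cases $3\le m<m_0$ remain open.

Soundararajan and Vargas [11, §5] asked for good lower bounds when $G=(\mathbb Z/2)^k$. The method gives the following.

**Theorem 2.** *There is an absolute constant $C$ such that any $k$ completely multiplicative functions $\mathbb N\to\{\pm1\}$ are simultaneously equal to $1$ on at least $((2k)^{-Ck}-o(1))x$ integers up to $x$.*

**Method.** As in [2], we pass to an integral equation and combine Hildebrand's sieve bound with subset sums in $G$. Additive combinatorics was also used for a related sieve problem in [1, 9].

The new tool is a switching argument (§4). It produces every element of $G$ at one and the same total size, and such a bound persists at all larger sizes. In §§5–6 we use it to show that a minimiser is very close to a step function. In §7 we show that the remaining deviations cannot lower the proportion.

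## 2. The continuous problem

Let $G$ be a finite abelian group. A *partial colouring* is a measurable $\chi:(0,\infty)\times G\to[0,1]$ with $\sum_g\chi(t,g)\le1$ for all $t$, and $\chi(t,0)=1$ for small $t$. It is a *colouring* if $\sum_g\chi(t,g)=1$ for all $t$. Its *defect* is $\int_0^\infty(1-\sum_g\chi(t,g))\,dt/t$.

A *point* $(t,g)$ has *size* $t$ and *colour* $g$. It is a *zero point* if $g=0$. *Mass* refers to the measure $\chi(t,g)\,dt/t$. The size $t_I$ and colour of a finite family $I$ of points are the sums of those of its members.

Let $\sigma(u,g)=\sigma_\chi(u,g)$ vanish for $u<0$, equal $1_{g=0}$ for small $u\ge0$, and satisfy
$$u\,\sigma(u,g)=\int_0^u\sum_{g'}\chi(t,g')\,\sigma(u-t,g-g')\,dt.\tag{1}$$
Applying a character of $G$ gives the scalar equation (1.8) of [3]. So the solution is unique and continuous on $[0,\infty)$. It is nonnegative because the kernel is.

Write $\exp(\nu)=\sum_{k\ge0}\nu^{*k}/k!$ for convolution on $\mathbb R\times G$. The series solution [3, (1.9)] reads
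$$\sigma=1_{[0,\infty)\times\{0\}}*\exp\big((\chi(t,g)-1_{g=0})\,dt/t\big).$$
Hence, if $\chi'$ is obtained by removing a part $\nu$ of the mass measure, supported away from $t=0$, then
$$\sigma_\chi=\sigma_{\chi'}*\exp(\nu).\tag{2}$$
Equation (1) is invariant under rescaling all sizes, and is compatible with passing to a quotient of $G$.

Let $\sigma_0$ be the scalar solution with kernel $\chi(t,0)$, and put
$$E(t)=\exp\int_0^t\frac{1-\chi(s,0)}s\,ds.$$
Then $E(t)$ is nondecreasing and $E(t)/t$ is nonincreasing. Hildebrand's theorem [8], in the form [4, Theorem 5], is the second inequality in
$$\sigma(u,0)\ge\sigma_0(u)\ge\rho(E(u)).\tag{3}$$

Our main task is to prove the following.

**Theorem 3.** *If $|G|=m\ge m_0$, then $\sigma(u,0)\ge\Gamma_m$ for every colouring and every $u>0$.*

**Lemma 1.** *Fix $G$. If $\sigma(u,0)\ge\gamma$ for all colourings and all $u>0$, then $\#\{n\le x:f(n)=0\}\ge(\gamma-o(1))x$ uniformly in $f$.*

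*Proof.* Let $F$ be completely multiplicative, with values in the $|G|$-th roots of unity, and put $D=\sum_{p\le x}|1-F(p)|/p$. We use two known results.

First, $x^{-1}\sum_{n\le x}F(n)\to0$ uniformly as $D\to\infty$ (Hall [5]). Second, for $x=y^U$, Propositions 2 and 3 of [3] give
$$\frac1x\sum_{n\le x}F(n)=\Theta\, s(U)+O\Big(\frac U{\log y}+\frac{e^D}U\Big),\qquad \Theta=\exp\sum_{p\le y}\sum_{k\ge1}\frac{F(p)^k-1}{kp^k}.$$
Here $s$, with $|s|\le1$, is the scalar solution for the following kernel. The kernel is $1$ for $t\le1$. For $t>1$ it is the average of $F(p)$ over $p\le y^t$ with weights $\log p$, after $F(p)$ is replaced by $1$ for $p\le y$.

Take a sequence of pairs $(f,x)$ with $x\to\infty$. Pass to a subsequence on which, for each character $\psi$ of $G$, the quantity $D$ for $F=\psi\circ f$ either stays below a constant $C$ or tends to infinity. Fix $U$. When $D\to\infty$, both the mean value and $\Theta$ tend to $0$. By Fourier inversion, the distribution of $f(n)$ for $n\le x$ is therefore
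$$\pi*\sigma_\chi(U,\cdot)+O(e^C/U)+o(1).$$
Here $\chi$ is a colouring, and $\pi=e^{-\Lambda}\exp(\Lambda\pi_0)$ for some $\Lambda\ge0$ and some probability measure $\pi_0$ on $G$.

Replace $\chi(t,\cdot)$ by $\pi_0$ for $\delta\le t\le\delta e^\Lambda$. By the series solution and continuity, the new solution at $U$ tends to $\pi*\sigma_\chi(U,\cdot)$ as $\delta\to0$. So the latter gives probability at least $\gamma$ to $0$. Finally let $U\to\infty$. ∎

**Deduction of Theorem 1(i) and (ii).** Part (i) follows from Theorem 3 and Lemma 1. The group $(\mathbb Z/\ell)^\times$ modulo $m$-th powers embeds in $\mathbb Z/m$. Using this to define $f$, with $f(\ell)=0$, gives $\gamma_m\ge\Gamma_m$.

For the converse we follow [2, §2]. Fix $u\in[m,2m]$ and let $y=x^{1/u}>m$. Each prime $p\in(y,x]$ is unramified in the field generated by $\zeta_m$ and the $m$-th roots of the other primes up to $x$. So adjoining $p^{1/m}$ to that field has degree $m$. Hence there is an automorphism that fixes $\zeta_m$ and all $p^{1/m}$ with $p\le y$, and multiplies $p^{1/m}$ by $\zeta_m$ for $y<p\le x$.

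By Chebotarev's theorem there is a prime $\ell>x$ for which $n\le x$ is an $m$-th power residue exactly when its number of prime factors exceeding $y$ is divisible by $m$. Thus $\gamma_m\le\rho(u)+p_m(u)$. ∎

## 3. Parameters

From now on $m$ is large and $L=\log m$. The notation $o(1)$ refers to $m\to\infty$ and is uniform in the colouring.

Define $\xi(t)>0$ for $t>1$ by $e^\xi=1+t\xi$, and put $\xi(1)=0$. We use the following standard facts ([7, Lemma 1], [12, Chapter III.5]). The function $\rho$ is log-concave on $[0,\infty)$, we have $-\rho'(w)/\rho(w)\sim\log w$, and
$$\log\rho(w)=-\int_1^w\xi(t)\,dt+O(\log 2w)=-w\big(\log w+\log\log w-1+o_{w\to\infty}(1)\big).$$
They imply
$$\rho(w+h)\ge m^{-(1+o(1))h}\rho(w)\qquad(0\le w\le w+h\le3m),\tag{4}$$
$$\rho(w-h)\ge m^{(1-o(1))h}\rho(w)\qquad(w\sim m,\ 0\le h\le w).\tag{5}$$
Put
$$S_k(w)=\frac1{k!}\int_{x_i\ge1,\ \sum x_i\le w}\frac{dx_1\cdots dx_k}{x_1\cdots x_k},$$
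so that $p_m\le S_m$. For $\beta>0$ put
$$N=\int_1^{4/3}e^{-\beta x}\frac{dx}x,\qquad \omega=\frac1N\int_1^{4/3}e^{-\beta x}\,dx,\qquad \kappa=Ne^{\beta\omega},\qquad v=m\omega.$$

**Lemma 2.** *There is $\beta\sim L/c$ for which $Q:=\rho(v)=\kappa^m/m!$. For this choice,*
$$v-m\sim\frac{cm}L,\qquad \kappa L\to e^{-c}=0.7569\ldots,\qquad Q=\Big(\frac{e^{1-c}+o(1)}{mL}\Big)^m,\qquad\Gamma_m\le3Q,$$
*and*
$$j!\,\rho(j\omega)\ge m^{-O(1)}\kappa^j\qquad(0\le j\le m).\tag{6}$$

*Proof.* Let $\beta=L/b$ with $0.1\le b\le1$. Then $\omega-1\sim b/L$ and $\kappa\sim eb/L$, so
$$\frac1m\log\frac{\kappa^m/m!}{\rho(v)}=1+\log b+b+o(1).$$
By continuity this vanishes at some $b=c+o(1)$, and the asymptotics follow. Since $e^{-\beta/3}=o(1/m)$,
$$S_m(v)\le\frac{e^{\beta v}}{m!}\Big(\int_1^\infty e^{-\beta x}\frac{dx}x\Big)^m\le2Q.$$
Thus $\Gamma_m\le3Q$.

For (6), note that $\xi'(t)=\xi/(1+t\xi-t)\ge1/t$. So $\phi(w)=\int_1^w(\xi(t)-\log t)\,dt$, extended by $0$ on $[0,1]$, is convex. By Stirling's formula,
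$$\log\big(j!\rho(j\omega)\big)=-(\omega-1)j\log j+(\omega-1-\omega\log\omega)j-\phi(j\omega)+O(L).$$
The main term is concave in $j$, vanishes at $j=0$, and equals $m\log\kappa+O(L)$ at $j=m$. ∎

## 4. Switching

The first lemma is a lower-bound counterpart of the monotonicity of $u^{-1}\int_0^u|\sigma|$ in the scalar theory [2].

**Lemma 3.** *For a colouring and $0<U\le u$,*
$$\sigma(u,0)\ge\frac1U\int_0^U\min_g\sigma(w,g)\,dw.$$

*Proof.* Let $\mu(w)=\min_g\sigma(w,g)$. By (1), $w\mu(w)\ge\int_0^w\mu$. So $w^{-1}\int_0^w\mu$ is nondecreasing and is at most $\mu(w)$. ∎

Let $\nu_1,\dots,\nu_d$ be finite measures on points, called *pools*. Draw independently $n_j$ points from pool $j$, using a probability density $\pi>0$ with respect to $\nu_j$. A subfamily $I$ of this sample that contains $k_j$ points from pool $j$ has *weight*
$$W(I)=\prod_j\frac{(n_j-k_j)!}{n_j!}\ \prod_{i\in I}\frac1{\pi(i)}.$$
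Unless stated otherwise, $\pi$ is constant on each pool. If pool $j$ has mass $\lambda$, each of its points in $I$ then contributes a factor at least $\lambda/n_j$.

**Lemma 4.** *Let $\Phi\ge0$ be a function on $\mathbb R$, regarded as having colour $0$. Let $F=\Phi*\exp(\sum\nu_j)$ and $H\subseteq G$. Suppose that on an event of probability at least $p$, the sample determines a unit interval $J\subseteq[0,U]$ with the following property: for every $w\in J$ and $g\in H$, some subfamily $I$ has colour $g$ and $W(I)\Phi(w-t_I)\ge B$. Then*
$$\int_0^U\min_{g\in H}F(w,g)\,dw\ge pB.$$

*Proof.* Fix $w$ and $g$. Since $\binom nk\frac{(n-k)!}{n!}=\frac1{k!}$, the expectation of
$$\sum_{I\text{ of colour }g}W(I)\,\Phi(w-t_I)$$
consists of the terms with all $k_j\le n_j$ in the expansion of $F(w,g)$. So $\min_{g\in H}F(w,g)$ is at least $B$ times the probability that the event occurs and $w\in J$. Integrate over $w$. ∎

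We also need two facts of a standard kind in additive group theory.

**Lemma 5.** *(a) Let $K\ne0$ be a finite abelian group. Any sequence of $|K|-1$ nonzero elements of $K$ contains, for some subgroup $H\ne0$, a subsequence of length $|H|-1$ whose set of subset sums is $H$.*

*(b) Let $D_i\subseteq\mathbb Z/m$ be nonempty sets with $\sum(|D_i|-1)\ge m-1$. If at least $m/2$ of them contain both $0$ and a generator, then $\sum D_i=\mathbb Z/m$.*

*Proof.* (a) Take a minimal nonzero subgroup $H$ containing at least $|H|-1$ terms, and keep exactly $|H|-1$ of them. Start with $\Sigma=\{0\}$. Replace $\Sigma$ by $\Sigma\cup(\Sigma+a)$ as long as some unused term $a$ enlarges it.

At the end, all unused terms lie in the stabiliser $H'$ of $\Sigma$. Suppose $H'\ne H$. By minimality there are at most $|H'|-1$ unused terms, so $|\Sigma|>|H|-|H'|$. As $\Sigma$ is a union of $H'$-cosets, this forces $\Sigma=H$. If $H'=H$, then $\Sigma=H$ immediately.

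(b) Let $H$ be the stabiliser of the sum. If $H=0$, Kneser's theorem [10, Theorem 4.4] gives $|\sum D_i|\ge1+\sum(|D_i|-1)\ge m$. Otherwise the quotient by $H$ has order at most $m/2$. Adding a set that contains $0$ and a generator enlarges every nonempty proper subset of the quotient, so the sum covers it. ∎

## 5. Proper subgroups

Write $z(\chi)=\inf_{u>0}\sigma_\chi(u,0)$, so that $z(\chi)\le1$.

Suppose that a partial colouring satisfies $\log E(1)\le1/100$. For $0<\theta\le1$, let $\nu_0$ be $\theta$ times the mass measure of the zero points with size in $[0.7,1]$. Let $\Phi_\theta$ be the density of $\sum_{k\ge1}\nu_0^{*k}/k!$. We claim that
$$\Phi_\theta(w)\ge\big(\theta/(20w)\big)^{1.25w}\qquad(w\ge13).\tag{7}$$

Indeed, $a(t)=\chi(t,0)1_{[0.7,1]}(t)$ satisfies $a*a\ge0.1$ on $[1.55,1.85]$. Choose an integer $k$ with $1.6k\le w\le1.8k$. In the $k$-fold convolution of $a*a$, restrict the $i$-th partial sum to lie within $0.025$ of $iw/k$. This gives $a^{*2k}(w)\ge200^{-k}$. Hence $\Phi_\theta(w)\ge\theta^{2k}200^{-k}/(2k)!$, which implies (7).

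**Lemma 6.** *Let $|G|\le m$, and let $\chi$ be a partial colouring with $\log E(T)\le1/100$. Let $K$ be a subgroup such that the points of size at most $T$ and colour in $K\setminus\{0\}$ have mass $\lambda>0$. Then there are a subgroup $H\le K$ of order $h\ge2$ and a partial colouring $\chi'$ by $G/H$ such that*
$$z(\chi)\ge\lambda^h\,m^{-1.3h}\,e^{-O(L^2)}\,z(\chi').$$
*The defect of $\chi'$ exceeds that of $\chi$ by at most $L^{-2}$.*

*Proof.* Rescale so that $T=1$, and take $\theta=L^{-2}$. Let $\nu_1$ be $\theta$ times the mass measure of the points in the statement. Remove $\nu_0+\nu_1$, which has mass at most $\theta$, to obtain $\chi''$.

There are $e^{O(L^2)}$ subgroups. Apply Lemma 5(a) and a union bound to $|K|-1$ independent points from $\nu_1$. We find a subgroup $H$, of order $h\ge2$, such that $h-1$ independent points have subset sums $H$ with probability
$$p\ge e^{-O(L^2)}\binom m{h-1}^{-1}\ge e^{-O(L^2)}\Big(\frac h{em}\Big)^h.$$
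Let $\chi'$ be the image of $\chi''$ in $G/H$.

If such a sample has total size $s$, take $J=[s+13,s+14]\subseteq[0,h+13]$. For $w\in J$ and any subfamily $I$ we have $13\le w-t_I\le h+13-|I|$. By (7),
$$W(I)\Phi_\theta(w-t_I)\ge B:=\lambda^h\Big(\frac\theta{20(h+13)}\Big)^{1.25(h+13)}.$$
Let $F=\Phi_\theta*\exp(\nu_1)$. For $u>h+13$, (2) and Lemma 4 give
$$\sigma_\chi(u,0)\ge\int_0^{h+13}\sum_{g\in H}\sigma_{\chi''}(u-w,-g)F(w,g)\,dw\ge pB\,z(\chi').$$
Here $pB\ge\lambda^hm^{-1.25h}L^{-O(h)}e^{-O(L^2)}$, which suffices. For $u\le h+13$, (3) and (4) give $\sigma_\chi(u,0)\ge m^{-1.1(h+13)}$, which also suffices. ∎

If the nonzero points have total mass greater than $1/200$, call the smallest of them, of total mass $1/200$, the *initial points*.

**Proposition 7.** *Let $\chi$ be a colouring by a group $G$ of order $m$. If the initial points whose colour does not generate $G$ have mass at least $L^{-2}$, then $z(\chi)\ge m^{-0.7m}$.*

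*Proof.* If $G$ is cyclic, its non-generators are covered by at most $\log_2m$ subgroups of prime index. Otherwise $G$ maps onto some $(\mathbb Z/q)^2$ with $q$ prime, and is covered by $q+1$ subgroups of index $q$. In both cases Lemma 6 applies with a subgroup $K$ of prime index $q$ and with $\lambda\ge L^{-4}/q$. The resulting order $h_1$ satisfies $2\le h_1\le m/q$, so $\lambda^{h_1}\ge m^{-o(m)}$.

Now apply Lemma 6 repeatedly, with $K$ the whole quotient group and $\lambda=1/200$. There are at most $\log_2m$ steps, so the defect stays below $1/200$. Stop when the nonzero points have total mass at most $1/200$. At that stage (3) gives $z\ge1/2$.

The orders $h_i\ge2$ have product at most $m$, so $\sum h_i\le h_1+m/h_1\le m/2+2$. Therefore $z(\chi)\ge m^{-0.65m-o(m)}$. ∎

**Proof of Theorem 2.** Let $\theta=1/(200k)$. Let $z_j$ be the infimum of $z(\chi)$ over partial colourings by $(\mathbb Z/2)^j$ of defect at most $(k-j)\theta$. If the nonzero points have mass at most $1/200$, then $z(\chi)\ge1/2$. In particular $z_0\ge1/2$.

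Otherwise rescale so that the initial points are the nonzero points of size at most $1$. Define $\nu_1$ and $\chi''$ as in Lemma 6, with this $\theta$ and with $K$ the whole group. Since $\nu_1$ has mass $\theta/200<1$, for $u>15$ we have
$$\sigma_\chi(u,0)\ge\int\!\!\int_{14}^{15}\big[\sigma_{\chi''}(u-w,0)\Phi_\theta(w)+\sigma_{\chi''}(u-w,g)\Phi_\theta(w-t)\big]\,dw\,d\nu_1(t,g).$$
By (7), and by passing to the quotient by $\{0,g\}$, this is at least $(\theta/300)^{20}z_{j-1}$. For $u\le15$, (3) gives $\sigma_\chi(u,0)\ge\rho(16)$. Thus $z_k\ge(2k)^{-Ck}$, and Lemma 1 applies. ∎

## 6. The structure of a minimiser

For the rest of the paper, $\chi$ is a colouring by a group $G$ of order $m$, and we assume
$$Z:=\sigma(u,0)\le\Gamma_m.\tag{8}$$
We must show that $Z\ge\Gamma_m$. Fix an absolute constant $0<\varepsilon\le10^{-3}$, small enough for Lemma 9 below.

Put $V=E(u)$. By (3) and Lemma 2, $\rho(V)\le3\rho(v)$, so $V\ge v-1$. By Proposition 7, the initial points of non-generating colour have mass less than $L^{-2}$. In particular $G$ is cyclic.

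Rescale so that $E(3/2)=3/2$. Then $t\le E(t)$ for $t\le3/2$, and $E(t)\le t$ for $t\ge3/2$. In particular $u\ge V$.

Call a nonzero point *low* if its size is at most $1-\varepsilon$, and *middle* if its size lies in $(1-\varepsilon,3/2]$. Together these have mass $\log(3/2)$. Let $\lambda_1$ be the mass of the low points.

**Proposition 8.** *We have $u=v+O(1)$ and $V=v+O(1)$. Moreover, $G$ can be identified with $\mathbb Z/m$ so that the low points and the middle points of colour other than $1$ have total mass $o(1/m)$.*

*Proof.* Let $\Phi$ be the scalar solution obtained by keeping only the zero points of size at most $3/2$. By (3),
$$\Phi(w)\ge\rho(\max(w,3/2))\ge\rho(w)/2\qquad(w\ge0).$$
Our pools will be disjoint parts of the remaining mass. By (2), the function $F$ of Lemma 4 is then at most $\sigma$.

We group the sampled points into *slots*. A slot has a *length* and a list of *options*. An option is a subfamily of the slot whose size is at most the length. The difference is its *gap*.

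Let $U\le\min(u,2m)$. Suppose that with probability at least $p$ both of the following hold:

- the total length of the slots is at most $U-1$;
- every $g\in G$ is the colour of a union $I$ of options, one from each slot, with $W(I)\rho(\text{total gap})\ge B$.

Let $J$ be the unit interval starting at the total length. Lemmas 3 and 4, with (4), give
$$Z\ge pB\,m^{-3}.\tag{9}$$
By (4), an additional gap $h$ costs a factor $m^{-(1+o(1))h}$. Two kinds of slot will be used more than once.

*Low slots.* Draw $r$ low points from a pool of mass $\lambda$. Each point is a slot, with length equal to its size. The options are to take it or omit it. If $j$ points are omitted, the factor contributed by weight and gap is at least
$$\frac{j!}{r!}\lambda^{r-j}m^{-j}\ge\frac{\lambda^r}{r!}e^{-\lambda m}.\tag{10}$$

*Triple slots.* Take two pools of middle points, each of mass $\lambda$. Their sets of colours must be disjoint, and the first must contain only generators. Form $r$ slots of length $3/2$, each with one point from each pool. The options are to take the first point, the second point, or neither. They have three distinct colours. Each slot contributes a factor at least
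$$\min\big(m^{-1.51},\ (\lambda/r)\,m^{-0.51}\big).\tag{11}$$

**Step 1: $\lambda_1\le0.8/L$.** Otherwise there is a pool of low points of mass $0.79/L$ whose colours are all generators. Use $m$ low slots. By Lemma 5(b), (9) and (10),
$$Z\ge e^{-o(m)}(0.79/L)^m/m!.$$
Since $\kappa L<0.76$, this exceeds $3Q$, contradicting (8).

**Step 2: there is a generator such that the middle points of all other colours have mass at most $10^{-4}$.** The middle points have mass at least $0.4$. Those of generating colour have mass at least $1/200-o(1)$.

If the claim fails, there are two pools of mass $10^{-4}$ suitable for triple slots. For the first pool, use a single generator if one has mass at least $10^{-4}$. Otherwise collect generators until their mass first reaches $10^{-4}$. Now $\lceil m/2\rceil$ triple slots give $Z\ge m^{-0.77m}$, again contradicting (8).

Identify this generator with $1\in\mathbb Z/m$. Let $\lambda_2\le10^{-4}$ be the mass of the middle points of the other colours.

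**Step 3: a sharp construction.** Let $R$ be a large constant, chosen below. Put
$$r_1=\lfloor\lambda_1mL\rfloor,\quad r_2=\lfloor\min(\lambda_2m^{1.2},m/20)\rfloor,\quad n=m-r_1-2r_2-R,\quad\lambda=\lambda_1+2\lambda_2.$$
Then $n\ge m/20$ and $\lambda_2m\le(r_2+1)/500$. We use four groups of slots.

(a) Use $r_1$ low slots, drawn from all the low points.

(b) Use $r_2$ triple slots. The first pool consists of the smallest middle points of colour $1$, of mass $\lambda_2$. The second consists of the middle points of other colours. By (11), each slot contributes at least $m^{-1.71}$.

(c) Use $n$ *main slots*. Their pool consists of the next smallest middle points of colour $1$, of mass $\log(4/3)$. Parametrise it increasingly by $x\in[1,4/3]$, with measure $dx/x$. The point with parameter $x$ has size
$$t\le E(t)\le e^\lambda x<1.4.$$
Sample it with density $\pi=e^{-\beta x}/N$. Each point is a slot, with length equal to its size, and may be taken or omitted.

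(d) Use $R$ *spare slots*, defined as follows. Let $J_i=(i/10,(i+1)/10]$ for $14\le i\le28$. The zero points of size in $(1-\varepsilon,3/2]$ have mass $\lambda_1-\log(1-\varepsilon)$. So colour $1$ has more than half of the mass in $J_{14}$.

- If colour $1$ has at least half of the mass in every $J_i$, a spare slot has length $3$. Its two options are a pair of colour-$1$ points from $J_{14}$, and a single colour-$1$ point from $J_{28}$.
- Otherwise let $i$ be the first index where this fails. A spare slot has length $(i+1)/10$. Its two options are a colour-$1$ point from $J_{i-1}$, and a point from $J_i$ of another colour, possibly $0$.

In both cases the two options have different colours and gaps at most $0.2$. The pools have mass $\gg1$, so each spare slot contributes at least $m^{-1/4}$. All the pools in (a)–(d) are disjoint.

*The good event.* The variables $\beta(x_i-1)$ in the main slots have variance $1+o(1)$ and bounded third moments. By the Berry–Esseen theorem, $|\sum x_i-n\omega|\le1$ with probability at least $m^{-1/2}$. The expected number of low slots of non-generating colour is at most $m/L$. So with probability $p\ge1/m$, we have $|\sum x_i-n\omega|\le1$ and there are at most $m/10$ such slots.

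On this event Lemma 5(b) applies, because $n+r_1+2r_2+R=m$. So every colour is attained by some choice of options.

*The weight.* Suppose that such a choice takes $k$ main points. They all have colour $1$, so we may take the $k$ with largest $x_i$. Their parameters sum to at least $k\omega-1$, and the omitted parameters sum to at most $(n-k)\omega+1$.

The main slots therefore have weight at least $\frac{(n-k)!}{n!}\kappa^ke^{-\beta}$ and gap at most $(n-k)\omega+1.001\lambda n+2$. By (4), (6) and (10) we may take
$$B=m^{-C}\,\frac{\kappa^n}{n!}\,m^{-1.01\lambda n}\cdot\frac{\lambda_1^{r_1}}{r_1!}e^{-\lambda_1m}\cdot m^{-1.71r_2}\cdot m^{-R/4},$$
where $C$ does not depend on $R$.

Put $\tau=r_1/m$. We have $n/\kappa\ge m$, $\lambda_1\ge\tau/L$ and $\binom m{r_1}\tau^{r_1}(1-\tau)^{m-r_1}\ge1/(m+1)$. Hence
$$\frac{\kappa^n}{n!}\frac{\lambda_1^{r_1}}{r_1!}\ge Q\,m^{2r_2+R}\binom m{r_1}\Big(\frac{\lambda_1}\kappa\Big)^{r_1}\ge\frac{Q\,m^{2r_2+R}}{m+1}\,e^{(1-\tau+c-o(1))r_1}.$$
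Since $n\le(1-\tau)m$, we also have
$$m^{-1.01\lambda n}e^{-\lambda_1m}\ge m^{-1-r_2/100}\,e^{-(1.01(1-\tau)+o(1))r_1}.$$
As $c>0.01$, it follows that $B\ge Q\,m^{3R/4-C-3}$. Fix $R$ so large that $pBm^{-3}>3Q$.

*The length.* On the good event the total length is at most
$$e^\lambda(n\omega+1)+(1-\varepsilon)r_1+\tfrac32r_2+3R\ \le\ v+2R+2-\tfrac12\varepsilon r_1-\tfrac14r_2.$$
Here we used $n\omega\le v-r_1-2r_2-R$ and $\lambda m\le(r_1+1)/L+(r_2+1)/250$. If $u$ exceeded this bound by at least $1$, then (9) would contradict (8). Therefore
$$v-1\le V\le u<v+2R+3-\tfrac12\varepsilon r_1-\tfrac14r_2.$$
Thus $u$ and $V$ are $v+O(1)$, and $r_1,r_2=O(1)$. The latter gives $\lambda_1\ll1/(mL)$ and $\lambda_2\ll m^{-1.2}$. ∎

## 7. The exact inequality

Rescale once more, by the factor $V/u=1-O(1/m)$, so that $u=V=E(V)$. Points keep their labels "low" and "middle". Now
$$t\le E(t)\le t+O(1)\quad(0\le t\le V),\qquad E(1)\le3/2,\qquad V-m\sim cm/L.\tag{12}$$

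Let $\nu$ be the mass measure of the nonzero points of size at most $V$. Call $E(t)$ the *height* of a point of size $t$. Under $\nu$, heights are distributed as $dx/x$ on $[1,V]$.

Call such a point *regular* if it has colour $1$ and is not low, and *irregular* otherwise. Write $\nu=\nu_{\rm reg}+\nu_{\rm irr}$ accordingly. Then:

- regular points have size at least $1-2\varepsilon$;
- irregular points of colour $1$ have size at most $1-\varepsilon$;
- by Proposition 8, irregular points of height at most $3/2$ have mass $\eta=o(1/m)$.

Define
$$A_k(w)=\frac1{k!}\int1_{\sum t_i\le w}\,d\nu_{\rm reg}^k,\qquad P_k(w)=\frac1{k!}\int\sigma_0\Big(w-\sum t_i\Big)\,d\nu_{\rm reg}^k.$$
For $g\ne0$, let $r(g)\in[1,m-1]$ be congruent to $-g$. Keeping only some terms of $\sigma=\sigma_0*\exp(\nu_{\rm reg})*\exp(\nu_{\rm irr})$ gives
$$Z\ge\rho(V)+P_m(V)+\int P_{r(g)}(V-t)\,d\nu_{\rm irr}(t,g).\tag{13}$$
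We will show that the last two terms total at least $p_m(V)$.

### 7.1 Growth estimates

For $0\le\theta\le1$ let $t_\theta=\theta t+(1-\theta)E(t)$. Let $\alpha$ be the image of $\nu_{\rm reg}$ under $t\mapsto t_\theta$, and let $d_k^\theta$ be the density of $\alpha^{*k}/k!$.

**Lemma 9.** *If $k\ge30$, $w\le(1+\varepsilon)k$ and $h\ge0.9$, then $d_k^\theta(w-h)\le\frac14d_k^\theta(w)$. For the same $k$ and $w$,*
$$P_k(w)\ge A_k(w)/3.\tag{14}$$

*Proof.* Suppose the regular points with size between $t$ and $t'>t$ have mass $s$. Then $t'\ge e^st$ and $E(t')\ge e^sE(t)$, so $t'_\theta\ge e^st_\theta$. Hence $\alpha$ has density at most $1/x$.

Also, $\alpha$ is supported on $[1-2\varepsilon,\infty)$ and gives mass at least $\log(3/2)-\eta$ to $[0,3/2]$. So on $[1,3/2]$ its density is within $3\varepsilon$ of $1/x$ in $L^1$. For small $\varepsilon$, it follows that $\alpha^{*6}$ has density at least an absolute constant $c_0>0$ on $[6.5,8]$.

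Let $\alpha_0$ be the restriction of $\alpha$ to $[1-2\varepsilon,1+4\varepsilon]$. Among $k$ numbers that are at least $1-2\varepsilon$ and have sum at most $(1+\varepsilon)k$, at least half lie in this interval. By symmetry,
$$\alpha^{*k}\le3^6\,\alpha_0^{*6}*\alpha^{*(k-6)}\qquad\text{on }[0,(1+\varepsilon)k].$$

The measure $\alpha_0^{*6}$ has density $O(\varepsilon^5)$. For $0.9\le h\le1.8$, its translate by $h$ is supported in $[6.5,8]$. If $\varepsilon$ is small enough, $3^6$ times this translate is at most $\frac14\alpha^{*6}$. This proves the first claim for such $h$. Larger $h$ follow by iteration.

Taking $\theta=1$ and integrating gives $A_k(w-1)\le A_k(w)/4$. Since $\sigma_0\ge\rho(3/2)>1/2$ on $[0,1]$, (14) follows. ∎

Now let $k\in\{m-2,m-1,m\}$. We have
$$S_k(k+y)=\frac{y^k}{k!}\int_{x_i\ge0,\ \sum x_i\le1}\ \prod_i\frac{dx_i}{1+yx_i}.$$
So the logarithmic derivative of $S_k$ at $k+y$ lies in $[k/y-1,\,k/y]$. Since $3<1/c<4$, (12) gives
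$$\frac{S_k'}{S_k}\ge3L\ \text{ on }(k,V+1],\qquad\frac{S_k'}{S_k}\le4L\ \text{ on }[V-1,V+1].\tag{15}$$

For $w\le V$, the part of $S_k(w)$ in which some variable exceeds $1.4$ is at most
$$\int_{1.4}^\infty S_{k-1}(w-x)\frac{dx}x\le kS_k(w-0.4)\le m^{-0.2}S_k(w).$$
For $1\le x\le1.4$, the regular points of size at most $e^\eta x$ have mass at least $\log x$. Comparing quantiles in each variable, we obtain
$$A_k(w)\ge\tfrac12S_k(w-\eta V)\qquad(w\le V).\tag{16}$$
Note that $\eta V=o(1)$.

**Lemma 10.** *We have*
$$A_m(V)+S_{m-1}(V-1)\le m^{1.1}\rho(V),\tag{17}$$
$$\sigma_0(w)\ge m^{(1-o(1))h}\rho(V)\qquad(h\ge1,\ 0\le w\le V-h).\tag{18}$$

*Proof.* By (8), (13), (14) and (16), we have $A_m(V)\le3\Gamma_m$ and $S_m(V-\eta V)\le6\Gamma_m$. By (15),
$$S_m(V-0.01)=o(\Gamma_m),\qquad S_m(V+0.01)\le m^{0.05}\Gamma_m.$$
But $\Gamma_m\le\rho(V-0.01)+S_m(V-0.01)$, so (4) gives $\Gamma_m\le m^{0.02}\rho(V)$. Also $mS_m(V+0.01)\ge\log(1.01)\,S_{m-1}(V-1)$. These bounds give (17).

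For $V/2\le t\le V$, (3) and (12) give $\sigma_0(V-t)\ge m^{-m/2-o(m)}$. On the other hand,
$$\int_0^V\chi(t,0)\sigma_0(V-t)\,dt=V\sigma_0(V)\le m^{-m+o(m)}.$$
Thus $\int_{V/2}^V\chi(t,0)\,dt\le m^{-m/3}$. Since $E(w)=w\exp\int_w^V\chi(t,0)\,dt/t$, we get $E(w)=w+o(1)$ on $[V/2,V]$. Together with (12), this gives $E(V-h)\le V-(1-o(1))h$ for $1\le h\le V$. Now (18) follows from (3) and (5). ∎

### 7.2 Irregular points

**Lemma 11.** *For every irregular point $(t,g)$,*
$$P_{r(g)}(V-t)\ge S_{m-1}(V-E(t))+A_m(V-t).$$

*Proof.* Write $r=r(g)$ and $w=V-t$, so that $w\ge V-E(t)$. The right side vanishes unless $w\ge(1-2\varepsilon)m$, so assume this.

**Case 1: $w\le(1+\varepsilon)r$.** Then $r\ge m/2$, and $P_r(w)\ge A_r(w)/3$ by (14). It suffices to show that both terms on the right are $o(A_r(w))$. Since $A_{k+1}(w)\le\frac{\log V}{k+1}A_k(w)$, this holds for $A_m(w)$.

If $r\le m-2$, then (16) gives
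$$A_r(w)\ge A_{m-2}(w)\ge\tfrac12S_{m-2}(w-1)\ge\frac{m-1}{2\log V}\,S_{m-1}(w).$$
If $r=m-1$, then $g=1$, so $t\le1-\varepsilon\le E(t)-\varepsilon$. By (15) and (16),
$$A_{m-1}(w)\ge\tfrac12\,m^{\varepsilon}S_{m-1}(V-E(t)).$$
In either case we are done.

**Case 2: $w>(1+\varepsilon)r$.** By (17), it suffices to show that $P_r(w)\ge m^{1.1}\rho(V)$.

The regular points of size at most $1+\varepsilon$ have mass at least $\log(1+\varepsilon)-\eta$. Those of size in $[1.3,1.4]$ have mass at least $\log(14/13)-3\varepsilon$. So there are intervals $I_1\subseteq[1-2\varepsilon,1+\varepsilon]$ and $I_2\subseteq[1.3,1.4]$, each of length $\varepsilon/4$, whose regular mass is at least an absolute constant $c_1>0$.

Let $j\in[0,r]$ be the largest integer with $j\max I_2+(r-j)\max I_1\le w$. In the integral defining $P_r(w)$, restrict $j$ variables to $I_2$ and the rest to $I_1$.

If $j=r$, the argument of $\sigma_0$ lies in $[0,V-1.3r]$. By (18) and $r!\le m^{r-1}$,
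$$P_r(w)\ge\frac{c_1^r}{r!}\,m^{1.29r}\rho(V)\ge m^{1.2}\rho(V).$$

If $j<r$, the argument of $\sigma_0$ lies in $[0,1+\varepsilon r/4]$. Using (3), (4), (12) and $r\le V/(1+\varepsilon)$, we get
$$P_r(w)\ge m^{-(1+\varepsilon/4)r-o(m)}\ge m^{-(1-\varepsilon/2)m}.$$
This exceeds $m^{1.1}\rho(V)=m^{-m+o(m)}$. ∎

### 7.3 Replacing sizes by heights

Put
$$p^*=\frac1{m!}\int\rho\Big(V-\sum E(t_i)\Big)\,d\nu_{\rm reg}^m.$$
With $\nu$ in place of $\nu_{\rm reg}$, this would be exactly $p_m(V)$. Bounding the tuples that contain an irregular point gives
$$p_m(V)\le p^*+\int S_{m-1}(V-E(t))\,d\nu_{\rm irr}.\tag{19}$$

**Lemma 12.** $\displaystyle P_m(V)\ge p^*-\int A_m(V-t)\,d\nu_{\rm irr}.$

*Proof.* Put $q(t)=\rho(E(t)-1)\in[0,1]$. Since $x\rho'(x)=-\rho(x-1)$, we have $\int q\,d\nu\le1$, and for $0\le w\le V$,
$$\rho(E(w))=1-\int_{t\le w}q\,d\nu,\qquad\rho(w)=1-\int_{E(t)\le w}q\,d\nu.\tag{20}$$
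Let $A_m^\theta(w)=\int_0^wd_m^\theta$, and define
$$\Psi(\theta)=A_m^\theta(V)-\int q(t)\,A_m^\theta(V-t_\theta)\,d\nu_{\rm reg}.$$
By (3) and the first identity in (20),
$$P_m(V)\ge\Psi(1)-\int A_m(V-t)\,d\nu_{\rm irr}.$$
By the second identity, $p^*\le\Psi(0)$. So it suffices to prove that $\Psi$ is nondecreasing.

Write $w=V-t_\theta$. Differentiating and using symmetry gives
$$\Psi'(\theta)=\int(E(t)-t)\Big[d_{m-1}^\theta(w)-\int q(t')\,d_{m-1}^\theta(w-t'_\theta)\,d\nu_{\rm reg}(t')-q(t)\,d_m^\theta(w)\Big]d\nu_{\rm reg}(t).$$
Here $E(t)\ge t$, $t'_\theta\ge0.9$ and $w\le(1+\varepsilon)(m-1)$. By Lemma 9, the inner integral is at most $\frac14d_{m-1}^\theta(w)$. By the same lemma,
$$d_m^\theta(w)=\frac1m\int d_{m-1}^\theta(w-t'_\theta)\,d\nu_{\rm reg}(t')\le\frac{\log V}{4m}\,d_{m-1}^\theta(w).$$
So the bracket is nonnegative.

To justify the differentiation, replace the indicator $1_{[0,\infty)}$ implicit in $A_m^\theta$ by a smooth nondecreasing function $\psi$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[\delta,\infty)$. This replaces each $d_k^\theta$ by $d_k^\theta*\psi'$, which satisfies the same inequalities. Then let $\delta\to0$. ∎

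### 7.4 Conclusion

Insert Lemmas 11 and 12 into (13), and use (19):
$$Z\ \ge\ \rho(V)+p^*+\int S_{m-1}(V-E(t))\,d\nu_{\rm irr}\ \ge\ \rho(V)+p_m(V)\ \ge\ \Gamma_m.$$
The last step holds because $m\le V\le2m$. This proves Theorem 3, and with it Theorem 1(i) and (ii).

For (iii), take $G=\mathbb Z/m$, and give colour $0$ to all sizes $t\le1$ and colour $1$ to all larger sizes. By (2), $\sigma(u,0)=\rho(u)+p_m(u)$ for $u\le2m$. At the minimising $u$ we have $Z=\Gamma_m$, so Proposition 8 applies. With (3), (4) and Lemma 2 it gives
$$m^{-O(1)}Q\le\rho(v+O(1))\le\Gamma_m\le3Q.$$
The formula for $Q$ in Lemma 2 now gives (iii). ∎
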